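\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
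\newcommand{\dd}{\mathrm{d}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Bd}{B(\tfrac1d\ZZ)}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Tropical Morse trees and line bundles]{Tropical Morse trees and line bundles\\ on Gross--Siebert mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a compact integral affine manifold with singularities, equipped with a consistent wall structure, and let $\cX$ be the associated polarized mirror family. Abouzaid, Gross and Siebert proposed that counts of tropical Morse trees in $B$ should define an $A_\infty$ structure which describes the line bundles $\cO_\cX(\ell)$. We prove this in every dimension and to all orders. After an infinitesimal perturbation at the rational points of $B$, the signed counts satisfy the $A_\infty$ relations, and they are the products between pairwise distinct objects in a minimal model of the dg category of these line bundles. The main step is to show that transport along broken lines defines a homotopy operator on a de Rham model of $\cX$, in spite of the singularities of $B$.
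\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Homological mirror symmetry \cite{Ko} and the Strominger--Yau--Zaslow conjecture \cite{SYZ} predict that Lagrangian sections of a torus fibration correspond to line bundles on the mirror. As the fibers shrink, holomorphic polygons bounded by sections should become gradient trees in the base $B$, as in the work of Fukaya--Oh \cite{FO}. The category of line bundles should therefore be computable by counting trees in $B$. This was shown by Kontsevich--Soibelman \cite{KS} for fibrations without singular fibers, and by Abouzaid \cite{Ab} for toric varieties.

When there are singular fibers, the affine structure on $B$ is singular and the mirror is built from a \emph{wall structure}, following Gross--Siebert \cite{GS11} and Gross--Hacking--Keel \cite{GHK}. In the general framework of Gross--Hacking--Siebert \cite{GHS}, a consistent wall structure on a compact $B$ gives a projective family $\cX$. For $d>0$, the module $H^0(\cX,\cO(d))$ has a basis of \emph{theta functions} $\vartheta_p$ indexed by the set $\Bd$ of $\frac1d$-integral points.

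In 2007, Abouzaid, Gross and Siebert proposed a \emph{tropical Morse category} for this setting. It has one object $L_\ell$ for each integer $\ell$. For $i\neq j$, the morphisms from $L_i$ to $L_j$ are spanned by $\frac{1}{j-i}$-integral points, and the products $\mu_k$ should count \emph{tropical Morse trees}, whose edges are straight except for bending at walls. The problem is to define these counts, prove the $A_\infty$ relations, and identify the result with the category of the line bundles $\cO(\ell)$. It was worked out for the elliptic curve in \cite[Chapter 8]{Clay}, and the proposal for singular $B$ is described in \cite[Section 4]{GS16}.

To our knowledge, the only part which has been established for singular $B$ is the formula for the product of two theta functions \cite{GHK,GHS}, that is, $\mu_2$ for $\ell_0<\ell_1<\ell_2$. There are two obstacles to going further. Every nonzero higher product involves the top cohomology of a negative line bundle, so it is not a statement about sections. Moreover, rational points often lie on walls or on the singular locus, so the spaces of trees are not cut out transversally.

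Two related results are of a different kind. Polishchuk \cite{Po} characterized the $A_\infty$ structure on $\bigoplus_d H^*(X,\cO(d))$ abstractly, for a variety $X$ whose intermediate cohomology vanishes. On the symplectic side, Bai--Haney \cite{BH} recently compared powers of the polarization on mirrors of toric degenerations with objects of a Fukaya category.

\subsection{The main result}

Let $B$ be a compact manifold of dimension $n$, possibly with boundary, which is glued from lattice polytopes. Suppose that it carries a consistent wall structure over a complete Noetherian local $\CC$-algebra $R$ with residue field $\CC$, for example $R=\CC[[t]]$. Put
\[
I_d:=\Bd \quad (d>0),\qquad I_d:=\Bd\setminus\partial B\quad (d<0).
\]
We call $d$ the \emph{level}. A point $p\in I_d$ has degree $|p|=0$ if $d>0$, and $|p|=n$ if $d<0$.

Take pairwise distinct integers $\ell_0,\dots,\ell_k$ with $k\ge2$, and points $p_i\in I_{\ell_i-\ell_{i-1}}$ and $p_0\in I_{\ell_k-\ell_0}$. In Section \ref{sec:trees} we define a signed and weighted count $\langle p_1,\dots,p_k;p_0\rangle\in R$ of tropical Morse trees. To deal with the lack of transversality, the flow which the edges follow is modified in infinitesimal neighborhoods of the rational points. A transverse tree still contributes its weight, with a sign (Remark \ref{rem:transverse}).

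\begin{theorem}[=Theorem \ref{thm:main}]\label{thm:intro}
There is a minimal $A_\infty$ category $\cT$ over $R$ with objects $L_\ell$, $\ell\in\ZZ$, and morphisms
\[
\Hom(L_i,L_j)=\bigoplus_{p\in I_{j-i}}R\cdot p\quad(i\ne j),\qquad \Hom(L_i,L_i)=H^*(B;R),
\]
which has the following properties.
\begin{enumerate}
\item For pairwise distinct objects, its products are
\[
\mu_k(p_1,\dots,p_k)=\sum_{p_0}\langle p_1,\dots,p_k;p_0\rangle\, p_0 .
\]
\item There is an $A_\infty$ quasi-isomorphism from $\cT$ to the dg category of the line bundles $\cO_\cX(\ell)$, which sends $L_\ell$ to $\cO_\cX(\ell)$ and each point $p$ of positive level to $\vartheta_p$.
\end{enumerate}
\end{theorem}

Since the powers of an ample line bundle split-generate the perfect complexes \cite{Ne}, we obtain:

\begin{corollary}
The counts of tropical Morse trees satisfy the $A_\infty$ relations, and up to $A_\infty$ isomorphism they do not depend on the perturbation. The split-closed derived category of $\cT$ is equivalent to $\mathrm{Perf}(\cX)$.
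\end{corollary}

\subsection{Homotopy operators from broken lines}

We use a dg algebra $A$ of piecewise smooth forms on $B$, whose coefficients are Laurent polynomials obeying the wall-crossing rules. A form with coefficient $z^m$ can be carried in the direction $-m$ in the cone over $B$, and allowed to branch at the walls as broken lines do. The key fact is that this transport preserves $A$ (Proposition \ref{prop:transport}). Integrating it in time gives a contraction of $A$ onto the span of the rational points, and this contraction also identifies $A$ with the \v Cech algebra of $\cX$. A point of negative level is represented by a smoothed delta-form. The sum over trees in homological perturbation theory then becomes an average of signed counts of tropical Morse trees, and concentrating the delta-forms turns the average into a single count.

The use of flows as homotopy operators goes back to Harvey--Lawson \cite{HL} and Kontsevich--Soibelman \cite{KS}. Homotopy operators which integrate the coefficient of $z^m$ along $-m$ were applied to scattering diagrams by Chan--Leung--Ma \cite{CLM}, and to theta functions by Leung--Ma--Young \cite{LMY}. In Lemma \ref{lem:average} we use the method of Chan--Ma \cite[Section 4]{CM}, who imposed point conditions by smoothed delta-forms and wrote each tree term as an integral over a moduli space of tropical disks. These works take place on nonsingular affine manifolds. The local analysis in Proposition \ref{prop:transport} extends the one used for theta functions in \cite{CPS,GHS}.

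\subsection{Remarks}
\begin{enumerate}
\item As in \cite{Clay}, trees are counted for pairwise distinct objects, which are the transversal sequences in the language of \cite{KS}. The theorem says that these products extend to all sequences. We do not give an enumerative description of the extension.
\item The theorem compares tropical geometry with coherent sheaves. The comparison of tropical Morse trees with holomorphic polygons is a separate problem, which we do not address.
\end{enumerate}

\section{Counting tropical Morse trees}\label{sec:trees}

\subsection{Wall structures}

We recall the setting of \cite{GHS} in a form which treats walls and slabs together.

\begin{notation}
Let $\fm$ be the maximal ideal of $R$, and let $R_N:=R/\fm^N$. Let $B$ be a compact connected piecewise linear (abbrev.\ PL) manifold of dimension $n\geq1$, possibly with boundary, presented as a polyhedral complex $\cP$ of lattice polytopes. We place each maximal cell $\sigma$ at height one in a lattice $\Lambda_\sigma\cong\ZZ^{n+1}$, and write $h$ for the height. The cones over the cells glue to the cone $CB$. For $x\in CB\setminus\{0\}$ we put $[x]:=x/h(x)\in B$. Thus a point $q\in\sigma$ lies in $\Bd$ when $dq\in\Lambda_\sigma$.
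\end{notation}

Given a rational polyhedral subdivision of $\cP$, we call its cells of dimensions $n$, $n-1$ and $n-2$ \emph{chambers}, \emph{walls} and \emph{joints}. For a chamber $\fu\subset\sigma$ we set $\Lambda_\fu:=\Lambda_\sigma$. For a wall $\fp$ of $\fu$, let $\nu:\Lambda_\fu\to\ZZ$ be the primitive functional which vanishes on $\fp$ and is nonnegative on $\fu$, and let $\Lambda_\fp:=\ker\nu$.

\begin{definition}
A \emph{wall structure over $R_N$} is such a subdivision, together with the following data for each wall $\fp$ between two chambers $\fu$ and $\fu'$:
\begin{enumerate}
\item a height-preserving identification $\Lambda_\fu=\Lambda_{\fu'}$ which is the identity on $\Lambda_\fp$, and under which $\nu\le0$ on $\fu'$;
\item a function $F_\fp\in R_N[\Lambda_\fp]$ whose exponents have height zero.
\end{enumerate}
If $\fu$ and $\fu'$ lie in the same maximal cell, the identification is the identity and $F_\fp\equiv1 \bmod \fm$. Otherwise $\fp$ is called a \emph{slab}, and $F_\fp\equiv0\bmod\fm$.
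\end{definition}

No condition is imposed on the monodromy of these identifications, so the affine structure may be singular. For $a\in R_N[\Lambda_\fu]$, let $a_k$ be the sum of the terms whose exponents satisfy $\nu=k$. A pair $(a,a')\in R_N[\Lambda_\fu]\times R_N[\Lambda_{\fu'}]$ is \emph{compatible along $\fp$} if
\begin{equation}\label{eq:compatible}
a'_k=F_\fp^{\,k}\,a_k\quad(k\ge0),\qquad a_k=F_\fp^{-k}\,a'_k\quad(k\le0).
\end{equation}
The compatible pairs form the subring $R_N[\Lambda_\fp][Z_+,Z_-]/(Z_+Z_--F_\fp)$, where $Z_+=(z^\zeta,F_\fp z^\zeta)$ and $Z_-=(F_\fp z^{-\zeta},z^{-\zeta})$ with $\nu(\zeta)=1$. If $\fp\subset\partial B$, we call $a$ compatible along $\fp$ when $a_k=0$ for all $k<0$.

\subsection{Broken paths and the mirror family}

\begin{definition}
A \emph{broken path of level $d$} is a continuous map $\beta$ from an interval to $CB\setminus\{0\}$, which runs successively through the open cones over chambers $\fu_0,\dots,\fu_r$ with constant velocities $-m_0,\dots,-m_r$. The \emph{exponents} $m_i\in\Lambda_{\fu_i}$ have height $d$, and $\beta$ passes from $\fu_{i-1}$ to $\fu_i$ over the relative interior of a wall $\fp_i$. Its \emph{weight} is
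\[
c(\beta):=\prod_{i=1}^r\Big(\text{coefficient of $z^{m_i}$ in } z^{m_{i-1}}F_{\fp_i}^{\nu(m_{i-1})}\Big),
\]
where $\nu\ge0$ on $\fu_{i-1}$ in the $i$-th factor. We require $c(\beta)\neq0$. The \emph{type} of $\beta$ is its list of chambers and exponents, and $m_\beta:=m_r$ is its final exponent.
\end{definition}

We may rescale $CB$ and the time simultaneously. The projections of broken paths to $B$ are the jagged paths of \cite{GS16,GHS}.

\begin{lemma}\label{lem:types}
The number of pieces of a broken path is bounded in terms of the wall structure over $R_N$. There are finitely many types with a given initial exponent, or with a given final exponent.

The paths $\beta:[0,T]\to CB$ of a type $\tau$ are parametrized by the points $(x,T)=(\beta(T),T)$ of an open convex polyhedral cone $P_\tau$. The initial point $s_\tau(x,T)$ has height $h(x)+dT$, and $(x,T)\mapsto(s_\tau(x,T),T)$ is the restriction of a linear isomorphism.
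\end{lemma}

\begin{proof}
Each bend, and each passage through a slab, contributes a factor in $\fm$. So there are fewer than $N$ of these events, and between them the path is a straight segment in one maximal cone. Since $\nu(m_i)=\nu(m_{i-1})$, each of these two exponents leaves finitely many possibilities for the other. The crossings are transverse, so the path is recovered by linear formulas from $T$ and either of its ends. It has type $\tau$ precisely when finitely many strict linear inequalities hold.
\end{proof}

For a joint $\fj$, project the cones over the chambers $\fu\supset\fj$ along the linear span of $\fj$. This gives a two-dimensional complex $\Sigma_\fj$ of cones $\bar\fu$. A \emph{local broken line} is a path $(-\infty,0]\to\Sigma_\fj\setminus\{0\}$ defined by the same rules, with nonzero velocities $-\bar m_i$. Its initial exponent $m$ satisfies $\bar m\in\bar\fu_0$. If $\bar m$ lies on the ray of a wall $\fp$, then $m\in\Lambda_\fp$, and we regard it as the same exponent on both sides of $\fp$. For a general point $\xi\in\Sigma_\fj$, put
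\[
\vartheta^\fj_m(\xi):=\sum_\gamma c(\gamma)z^{m_\gamma},
\]
where $\gamma$ runs over the local broken lines with initial exponent $m$ which end at $\xi$.

\begin{definition}\label{def:consistent}
A wall structure over $R_N$ is \emph{consistent} if, for all $\fj$ and $m$, the sum $\vartheta^\fj_m(\xi)$ depends only on the chamber containing $\xi$, and its values are compatible along all walls containing $\fj$.

A consistent wall structure over $R$ is a sequence of such structures over the rings $R_N$, in which the reduction of the $(N+1)$-st is obtained from the $N$-th by subdividing and inserting walls with $F_\fp=1$.
\end{definition}

\begin{remark}
Consistent wall structures in the sense of \cite{GHS}, with trivial gluing data, satisfy this condition at all interior joints. Here $F_\fp$ for a slab is the slab function times the monomial given by the kink, and consistency lifts from $B$ to $CB$ by \cite[Section 4]{GHS}. For a joint in a codimension two cell of $\cP$, our condition is the definition in \cite[Section 3.2]{GHS}. At the other interior joints, the collections which are compatible around $\fj$ form a copy of the ring of a chamber or a slab. Their coefficients in the asymptotic directions can therefore be prescribed, order by order. Tracing the coefficients backwards through \eqref{eq:compatible} shows that the collection with the single asymptotic term $z^m$ is $\vartheta^\fj_m$. If $\partial B\ne\emptyset$, we impose the condition at the boundary joints as well.
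\end{remark}

From now on we fix a consistent wall structure over $R$. For $d>0$ and $p\in I_d$, a \emph{broken line from $p$} is a broken path on $(-\infty,0]$ with initial exponent $dp$. The theta function is given at a general point $x\in B$ by $\vartheta_p(x):=\sum_\beta c(\beta)z^{m_\beta}$, summed over the broken lines from $p$ which end at $x$. Modulo $\fm$, it is $z^{dp}$ on the maximal cells containing $p$ and zero on the others. Together with $1$, the theta functions form a basis of a graded $R_N$-algebra $S_N$ \cite{GHS}; this also follows from Proposition \ref{prop:contraction}. Let $S$ be the degreewise limit of the $S_N$. The \emph{mirror family} is the flat projective $R$-scheme
\[
\cX:=\Proj S .
\]

The level one theta functions $\vartheta_v$ attached to the vertices $v$ of $\cP$ have no common zero on $\cX$. Indeed, modulo $\fm$, a power of $\vartheta_p$ is divisible by $\vartheta_v$ for any vertex $v$ of the smallest cell containing $p$. We let $\cL$ be the dg category with objects $\ell\in\ZZ$, in which $\Hom(i,j)$ is the ordered \v Cech complex of $\cO(j-i)$ for the affine cover $\{\vartheta_v\neq0\}$.

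\subsection{Trees and their perturbations}

Fix pairwise distinct integers $\ell_0,\dots,\ell_k$, and points $p_1,\dots,p_k,p_0$ as in the introduction. A \emph{ribbon $k$-tree} is a planar trivalent tree with $k$ ordered incoming edges and one outgoing edge. An edge $e$ which collects the incoming edges numbered $i+1,\dots,j$ has \emph{label} $(\ell_i,\ell_j)$ and level $d_e:=\ell_j-\ell_i\neq0$. We call $e$ positive or negative according to the sign of $d_e$. Different edges of a tree have different labels.

\begin{definition}[cf.\ \cite{Clay,GS16}]\label{def:tree}
A \emph{tropical Morse tree} consists of a ribbon $k$-tree, a point in the interior of a chamber for each trivalent vertex, and a broken path of level $d_e$ for each edge $e$, up to rescaling. The projected paths must join the points assigned to their vertices, and the following must hold.
\begin{enumerate}
\item The $i$-th incoming edge is a broken line from $p_i$ if it is positive. If it is negative, it has exponent $d_ep_i$ and projects to the point $p_i$.
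\item The outgoing edge has exponent $d_ep_0$ and projects to $p_0$ if it is positive. If it is negative, it is defined on $[0,\infty)$ and has final exponent $d_ep_0$.
\item The internal edges have finite positive duration.
\item At each vertex, the initial exponent of the edge which leaves is the sum of the final exponents of the two edges which arrive.
\end{enumerate}
Its weight is the product of the weights of its edges.
\end{definition}

The height increases along a broken path of negative level. We call the initial height divided by the final height the \emph{ratio} of the path. We measure distances by fixed Euclidean norms on the maximal cells.

\begin{lemma}\label{lem:sink}
For given $N$ and $d<0$, there is a constant $C$ with the following property. Every broken path of level $d$ and ratio $\lambda<1/C$ has final exponent $dq$ for a point $q\in\Bd$ of its last chamber, and its projection ends within distance $C\lambda$ of $q$.
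\end{lemma}

\begin{proof}
Consider a piece in a chamber $\fu$, and write its exponent as $dq$, with $q$ in the affine span of $\fu$. The vector $x-h(x)q$ is constant along it, so $[x]-q$ is inversely proportional to $h(x)$. If $q\notin\fu$, the distance from $q$ to $\fu$ is bounded below because $dq$ is integral. The height then grows along the piece by a bounded factor. If $q\in\fu$, the piece never reaches a wall, so it is the last one. The claim follows because the number of pieces is bounded.
\end{proof}

\begin{notation}
For each rational point $q\in B$, fix a PL chart centered at $q$, with values in $\RR^n$, or in $\{y_1\ge0\}$ if $q\in\partial B$. We take it to be affine if $q$ is interior to a maximal cell. For given $N$, let $U_q$ be a small open cube or half cube about $0$ in this chart, whose closure meets only chambers and walls containing $q$.

We introduce countably many small positive parameters:
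\begin{itemize}
\item a number $\lambda_{ij}$ for each label $(i,j)$ of negative level;
\item the $n$ coordinates of a point $a_{ij,q}\in U_q$, for each such label and each $q\in I_{j-i}$;
\item the $n$ coordinates of one further point $b$.
\end{itemize}
We fix a total order on the parameters, in which the coordinates of $b$ come last. The charts and this order form the \emph{perturbation datum}. For an edge $e$ with label $(i,j)$, we write $\lambda_e$ and $a_{e,q}$.
\end{notation}

\begin{definition}\label{def:perturbed}
A \emph{perturbed tree} is defined as in Definition \ref{def:tree}, with these changes.
\begin{enumerate}
\item A negative incoming edge sits at $a_{e,p_i}$, and a positive outgoing edge sits at $b\in U_{p_0}$. Their exponents are unchanged.
\item A negative outgoing edge is stopped when its ratio is $\lambda_e$.
\item A negative internal edge either has ratio greater than $\lambda_e$, or is a path of ratio $\lambda_e$ followed by a \emph{tail}.
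\end{enumerate}
In the last case, Lemma \ref{lem:sink} shows that the path ends at a point $y\in U_q$ with exponent $d_eq$. The tail keeps this exponent and has weight $1$. If $q\notin\partial B$, it moves from $y$ towards $a=a_{e,q}$ one coordinate at a time, and stops at a point
\begin{equation}\label{eq:tail}
x=(a_1,\dots,a_{j-1},x_j,y_{j+1},\dots,y_n),\qquad x_j\text{ strictly between }y_j\text{ and }a_j .
\end{equation}
We call this an \emph{interior tail}, and put $j_e:=j$ and $\varsigma_e:=\sgn(a_j-y_j)$. If $q\in\partial B$, the tail stops at a point $(x_1,y_2,\dots,y_n)$ with $0<x_1<y_1$.
\end{definition}

\subsection{The counts}

The \emph{combinatorial type} $\Gamma$ of a perturbed tree records the ribbon tree, the chambers of the vertices, the types of the paths, and the tails together with $j_e$ and $\varsigma_e$. By Lemma \ref{lem:types}, there are finitely many types for each $N$. The weight $c(\Gamma)$ depends only on the type.

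Each negative incoming edge and each interior tail involves one point $a_{e,q}$, which we call its \emph{target}. Let $\fM_\Gamma$ be the space of trees of type $\Gamma$ in which the targets vary freely in their cubes. Going backwards from the outgoing edge, such a tree is determined by the following coordinates:
\begin{itemize}
\item for a negative outgoing edge, the $n$ chart coordinates of its end;
\item for an internal edge without tail, its duration $T_e$, normalized so that the final height is $1$;
\item for an edge with a tail, $(a_j,\dots,a_n,y_1,\dots,y_j)$ if the tail is interior, and $y_1$ otherwise.
\end{itemize}
We order both the coordinates and the targets recursively: at each vertex, those of the first branch come first, then those of the second branch, then those of the edge which leaves. Thus $\fM_\Gamma$ is an open semialgebraic subset of some $\RR^D$, and the $w$ targets define a piecewise smooth semialgebraic map
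\[
\ev:\fM_\Gamma\to(\RR^n)^w,\qquad D-nw=k-2+|p_0|-\sum_{i=1}^k|p_i|.
\]
We set $\langle p_1,\dots,p_k;p_0\rangle=0$ unless $D=nw$, which we now assume.

For an incoming or internal edge $e$, let $D_e$ and $w_e$ be the numbers of coordinates and targets on the branch ending with $e$, including $e$ itself. Put $g_e:=nw_e-D_e$. Writing $e_1,e_2$ for the first and second edges arriving at a vertex $v$, we define
\begin{equation}\label{eq:sign}
\epsilon(\Gamma):=\prod_v(-1)^{g_{e_1}(1+D_{e_2})}\prod_{\text{interior tails}}(-1)^{1+n(j_e+g_e)}\varsigma_e .
\end{equation}
Call a point of $\fM_\Gamma$ \emph{nondegenerate} if $\ev$ is smooth near it and has nonzero Jacobian there. Let $n_\Gamma(\lambda,a,b)$ be the number of nondegenerate points of $\ev^{-1}(a)$, counted with the sign of the Jacobian. This is a bounded integer-valued semialgebraic function of finitely many of the parameters.

Let $f$ be a semialgebraic function of finitely many parameters which takes finitely many values. We write $\Lim f$ for its iterated limit as the parameters tend to $0^+$, starting with the last one. It exists because such a function of one variable is constant on an interval $(0,\varepsilon)$, and the limit is semialgebraic in the remaining variables. By Fubini's theorem, the set $\{f=\Lim f\}$ has positive measure in every neighborhood of $0$. As this set is semialgebraic,
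\begin{equation}\label{eq:box}
\text{$f=\Lim f$ on open boxes of positive parameters arbitrarily close to $0$.}
\end{equation}
Applying this to an indicator function shows that $\Lim$ ignores semialgebraic sets of positive codimension.

\begin{definition}\label{def:count}
The \emph{count of tropical Morse trees} is given modulo $\fm^N$ by
\[
\langle p_1,\dots,p_k;p_0\rangle:=\sum_\Gamma\epsilon(\Gamma)\,c(\Gamma)\,\Lim n_\Gamma .
\]
\end{definition}

For small parameters, the fiber $\ev^{-1}(a)$ does not depend on the sizes of the cubes. Subdividing the chambers only removes trees which meet a new joint, or in which a path has an end on a new wall. These trees occur for a set of parameters of positive codimension. So the counts for different $N$ are compatible, and define an element of $R$.

\begin{remark}\label{rem:transverse}
A tree in the sense of Definition \ref{def:tree} is a point of $\ev^{-1}(0)$ for $b=0$ and all small $\lambda$. If it is nondegenerate, the implicit function theorem shows that it persists uniquely under the perturbation, so it contributes $\pm c(\Gamma)$. For $\ell_0<\ell_1<\ell_2$, Definition \ref{def:count} counts pairs of broken lines meeting at a general point near $p_0$, which is the multiplication rule of \cite{GHS}.
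\end{remark}

\section{A de Rham model of the mirror family}

In this section $N$ is fixed, and we work over $R_N$.

\subsection{The dg algebra of compatible forms}

A \emph{piecewise smooth form} on a polyhedron is given by a finite polyhedral subdivision and a complex-valued form on each top-dimensional cell, smooth up to the boundary. Forms are identified under refinement. Cells of codimension one are called \emph{facets}. We write $\Omega(B)$ for the piecewise smooth forms whose two pullbacks to each interior facet agree; this complex computes $H^*(B;\CC)$. The forms with compact support in $U_q$ make up the subcomplex $\Omega_c(U_q)$.

\begin{definition}
A \emph{compatible form of level $d$} on $B$ is given by a subdivision refining the chambers, and a finite sum $\sum_m\alpha_mz^m$ on each top cell in a chamber $\fu$. Here $m\in\Lambda_\fu$ has height $d$, and $\alpha_m$ is a smooth form with values in $R_N$. The two pullbacks to a facet inside a chamber must agree, and the pullbacks to a facet in a wall must be compatible along that wall.

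We write $A_d$ for the complex of these forms, and $A:=\bigoplus_{d\in\ZZ}A_d$. Compatible forms on $B\times[0,T]$, and on cones, are defined in the same way.
\end{definition}

Since compatible pairs form a ring, $A$ is a commutative dg algebra under $\dd$ and $\wedge$.

A compatible form on $B\times[0,T]$ restricts to compatible forms at both ends, and its integral over $[0,T]$ is compatible and satisfies Stokes' formula. To see this, refine the subdivision so that, over each cell of $B$, the cells are separated by graphs of affine functions. The integral is then smooth on each cell and commutes with pullback to facets, and the boundary terms on the intermediate graphs cancel. The same argument applies to integration along a coordinate of a PL chart. In all fiber integrals, the differentials of the fiber coordinates are moved to the left.

\subsection{Transport along broken paths}

Let
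\[
Y:=\{(x,T)\in CB\times\RR_{\ge0}\mid h(x)>0,\ h(x)+dT>0\}.
\]
For $\alpha\in A_d$, we define a piecewise smooth form on $Y$ by
\begin{equation}\label{eq:Phi}
\Phi\alpha:=\sum_\tau c(\tau)\,\mathbf 1_{P_\tau}\,[s_\tau]^*(\alpha_{m_0})\,z^{m_r}.
\end{equation}
Here $\tau$ runs over the types of level $d$, with initial and final exponents $m_0$ and $m_r$, and $\alpha_{m_0}$ is taken on the initial chamber of $\tau$. The sum is finite by Lemma \ref{lem:types}. The individual terms are discontinuous, because paths which pass on opposite sides of a joint have different types.

\begin{prop}\label{prop:transport}
The form $\Phi\alpha$ is compatible.
\end{prop}

\begin{proof}
Subdivide $Y$ into finitely many cones lying over chambers, so that the closure of each relevant $P_\tau$ is a union of cells, each of which is mapped by $[s_\tau]$ into a cell of $\alpha$. Put $w_m:=(-m,1)$. Moving along $w_m$ prolongs the last piece of a path with final exponent $m$, and does not change its initial point. Also, the paths which end just after crossing a wall are the continuations of those which end just before it, and no path enters through $\partial B$. This gives three properties.
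\begin{enumerate}
\item[(i)] On each cell, the coefficient of $z^m$ is invariant under $w_m$ and is annihilated by contraction with $w_m$. Its two pullbacks agree on any facet which is transverse to $w_m$ and does not lie over a wall.
\item[(ii)] On facets over a wall, the compatibility conditions hold for all $k\ne0$.
\item[(iii)] The restriction of $\Phi\alpha$ to $T=0$ is the pullback of $\alpha$.
\end{enumerate}
It remains to consider a facet $f$ between two cells, and an exponent $m$ with $w_m$ tangent to $f$. Let the \emph{jump} $J_{f,m}$ be the difference of the two pullbacks of the coefficient of $z^m$ to $f$. We must show that all jumps vanish.

Suppose that they all vanish modulo $\fm^r$, but that some $J_{f,m}$ is nonzero modulo $\fm^{r+1}$. Let $\rho$ be the smallest cell of $\cP$ over which $f$ lies. In $C\rho\times\RR$, draw the line $E$ with direction $w_m$ through a point of $f$ where the jump is nonzero modulo $\fm^{r+1}$. By choosing this point generally, we ensure that $E$ meets no cell of codimension at least three, and no cell of codimension two which is parallel to $w_m$.

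Replace $f$ by the first facet along $E$ which contains a segment of $E$ where the jump for $m$ is nonzero modulo $\fm^{r+1}$. Going backwards along $E$, the time $T$ decreases and $h+dT$ is constant, so $E$ enters $f$ at a point $y\in Y$. This point lies in the relative interior of a cell $g$ of codimension two. By (i), the pullback of $J_{f,m}$ to $g$ is nonzero at $y$ modulo $\fm^{r+1}$. We derive a contradiction in two cases.

\emph{Case 1: $g\subset\{T=0\}$.} If $g$ does not lie over a wall, or if $\nu(m)=0$, then (i) and (iii) identify the two sides of $J_{f,m}|_g$ with the two pullbacks of $\alpha_m$ to $g$. These agree. Otherwise $f$ lies over the chamber $\fu'$ into which $-m$ points. By (i)--(iii), one side is then the coefficient of $z^m$ in $\alpha|_{\fu'}$. The other side is its coefficient in $F_\fp^{\nu(m)}\alpha|_\fu$, where $\fu$ is the opposite chamber, or zero for a boundary wall. These also agree on $g$, since $\alpha$ is compatible.

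\emph{Case 2: $T>0$ at $y$.} Project a neighborhood of $y$ along $g$ to obtain a two-dimensional cone complex $\Sigma$. If $g$ lies over a joint $\fj$, then $\Sigma$ is a subdivision of $\Sigma_\fj$ and $\bar w_m=-\bar m$. Otherwise $\Sigma$ is a plane with at most one straight wall, or a half plane. We define local broken lines in $\Sigma$ with velocities $\bar w_m\ne0$. Their sums $\vartheta_{m'}$ are constant on chambers and compatible along walls. This is Definition \ref{def:consistent} in the case of a joint, and is immediate in the other cases.

Pulling $\Phi\alpha$ back to $g$ and evaluating at $y$ gives a function $\sum_m\phi_mz^m$ on $\Sigma$, which is constant on each two-dimensional cone. Tracing backwards by means of (i) and (ii), we find for general $\xi$ that
\[
\phi_m(\xi)=\sum_\gamma c(\gamma)\,\phi_{m'}(\gamma(-\infty)).
\]
Here $\gamma$ runs over the local broken lines which end at $\xi$ with exponent $m$, the exponent $m'$ is the initial one of $\gamma$, and $\gamma(-\infty)$ stands for the cone which contains $\gamma(t)$ for $t\ll0$. This cone contains the ray $-\RR_{\geq0}\bar w_{m'}$. At most two cones do so, and the values of $\phi_{m'}$ on them differ by a jump. Let $\phi^\infty_{m'}$ be one of these values. Then
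\[
\phi_m(\xi)=\sum_{m'}\phi^\infty_{m'}\cdot\big(\text{coefficient of $z^m$ in }\vartheta_{m'}(\xi)\big)+\sum_\gamma c(\gamma)J_\gamma,
\]
where each $J_\gamma$ is zero or, up to sign, a jump at $y$.

The first sum takes the same value on the two sides of $f$. In the second sum, $J_\gamma\equiv0\bmod\fm^r$, and $c(\gamma)\in\fm$ unless $\gamma$ is straight and stays over one maximal cell of $\cP$. For such a line $\gamma$ we have $m'=m$, and $J_\gamma$ is zero or the jump along the segment of $E$ just before $y$. By the choice of $f$, this vanishes modulo $\fm^{r+1}$. Hence $J_{f,m}|_g$ vanishes at $y$ modulo $\fm^{r+1}$, which is a contradiction.

By induction on $r$, all jumps vanish.
\end{proof}

We now restrict to $h(x)=1$. For $T>0$ with $1+dT>0$, let $\Phi_T\alpha$ be the restriction of $\Phi\alpha$ to $B\times\{T\}$, and let $H_T\alpha$ be its integral over $[0,T]$. Both belong to $A_d$. Since $\Phi$ commutes with $\dd$, we have
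\begin{equation}\label{eq:homotopy}
\dd H_T+H_T\dd=\Phi_T-\mathrm{Id}.
\end{equation}
For fixed $T$, the map $x\mapsto[s_\tau(x,T)]$ is an affine isomorphism. Apart from $T>0$, the inequalities defining $P_\tau$ involve $T$ only through $s_\tau$. So for every such $T$, formula \eqref{eq:Phi} gives $\Phi_T\alpha$ at almost every point of $B$.

\subsection{The homotopy operator}

We first treat the cubes $U_q$, using the Poincar\'e lemma with compact supports as in \cite[Section 4]{BT}. For $q\notin\partial B$, choose a smoothed delta-form
\[
\delta_q=\delta_1(x_1)\,\dd x_1\wedge\dots\wedge\delta_n(x_n)\,\dd x_n\in\Omega^n_c(U_q),\qquad \int_\RR\delta_j=1 .
\]
With $\iota_j$ denoting contraction with $\partial/\partial x_j$, put
\[
e_j\omega:=\delta_j\,\dd x_j\wedge\int_\RR\iota_j\omega,\qquad k_j\omega:=\int_{-\infty}^{x_j}\iota_j(\omega-e_j\omega),\qquad \kappa_q:=\sum_{j=1}^nk_je_{j-1}\cdots e_1,
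\]
where the integrals are taken in the $j$-th variable. These operators preserve $\Omega_c(U_q)$, the $e_j$ are chain maps, and $\dd k_j+k_j\dd=\mathrm{Id}-e_j$. Therefore
\[
(\dd\kappa_q+\kappa_q\dd)\,\omega=\omega-\delta_q\int_{U_q}\omega .
\]
For $q\in\partial B$, put $\kappa_q\omega:=-\int_{x_1}^\infty\iota_1\omega$, so that $\dd\kappa_q+\kappa_q\dd=\mathrm{Id}$.

Let $V_d$ be the free graded $R_N$-module on $I_d$ for $d\neq0$, and let $V_0:=H^*(B;R_N)$.

\begin{prop}\label{prop:contraction}
For every $d$ there are chain maps $\iota:V_d\to A_d$ and $\pi:A_d\to V_d$, and an operator $K$ on $A_d$, such that $\pi\iota=\mathrm{Id}$ and $\dd K+K\dd=\mathrm{Id}-\iota\pi$. For $d\neq0$ they can be chosen as follows.
\begin{enumerate}
\item If $d>0$, then
\[
\iota(p)=\vartheta_p,\qquad \pi(\alpha)=\sum_{p\in I_d}\alpha_{dp}(p)\,p,\qquad K=-H_\infty ,
\]
where $\alpha_{dp}(p)$ is the value at $p$ of the $0$-form part of $\alpha_{dp}$.
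\item If $d<0$, let $\lambda>0$ be small and $T:=(1-\lambda)/|d|$. Then $\Phi_T\alpha=\sum_{q}r_q(\alpha)z^{dq}$ with $q\in\Bd$ and $r_q(\alpha)\in\Omega_c(U_q)\otimes R_N$, and
\[
\iota(q)=\delta_qz^{dq},\qquad\pi(\alpha)=\sum_{q\in I_d}\Big(\int_{U_q}r_q(\alpha)\Big)q,\qquad K=-H_T+\sum_qz^{dq}\kappa_qr_q .
\]
\end{enumerate}
\end{prop}

\begin{proof}
For $q\in\Bd$, the vector $dq$ lies in $\Lambda_\fp$ for every wall $\fp$ through $q$. So the coefficient of $z^{dq}$ in a compatible form has no jumps on $U_q$. Conversely, $\omega z^{dq}\in A_d$ for all $\omega\in\Omega_c(U_q)$.

Let $d>0$. A finite polyhedral subdivision of $B\times[0,\infty)$ is a product for large $T$. A type which occurs for arbitrarily large $T$ is the type of a broken line from some $p\in I_d$, and then
\[
[s_\tau(x,T)]=\frac{s_\tau(x,0)+T\,dp}{1+dT}.
\]
This is smooth in $(x,1/T)$ up to $1/T=0$, where it equals $p$. So $H_\infty$ and $\Phi_\infty$ are defined, preserve $A_d$, and satisfy \eqref{eq:homotopy}. Moreover, $\Phi_\infty\alpha=\sum_p\alpha_{dp}(p)\vartheta_p$. Taking $\alpha=\chi z^{dp}$ for a cut-off function $\chi$ at $p$ shows that $\vartheta_p\in A_d$. It is a closed $0$-form, so \eqref{eq:homotopy} gives $\iota\pi\iota=\iota$. The $\vartheta_p$ are independent modulo $\fm$, so $\iota$ is injective and $\pi\iota=\mathrm{Id}$.

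Let $d<0$. The paths which contribute to $\Phi_T$ have ratio $\lambda$, so the expression for $\Phi_T\alpha$ follows from Lemma \ref{lem:sink}. The homotopy identity follows from \eqref{eq:homotopy} and the identities for $\kappa_q$. Finally, $\Phi_T$ acts on $\delta_qz^{dq}$ by the homothety with center $q$ and ratio $\lambda$, which preserves the integral. So $\pi\iota=\mathrm{Id}$.

Let $d=0$. A path at height one with nonzero exponent spends a bounded time in each chamber, so its duration is bounded. For large $T$, the map $\Phi_T$ is therefore the projection of $A_d$ onto $\Omega(B)\otimes R_N\cdot z^0$. We compose it with any $\CC$-linear contraction of $\Omega(B)$ onto its cohomology.
\end{proof}

The class of $\delta_qz^{dq}$ does not depend on $\delta_q$. Hence the isomorphisms $V_d\cong H^*(A_d)$ do not depend on $\lambda$ or on the delta-forms, and they are compatible with reduction from $R_{N+1}$ to $R_N$.

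\subsection{Comparison with the \v Cech complex}

For a level-graded commutative dg algebra $M$ over $S_N$, let $\check C(M)$ be the total \v Cech algebra of the localizations $M[\vartheta_I^{-1}]$. Here $I$ is a nonempty set of vertices of $\cP$, and $\vartheta_I:=\prod_{v\in I}\vartheta_v$. Any level-graded dg algebra $M$ defines a dg category with objects $\ell\in\ZZ$ and $\Hom(i,j)=M_{j-i}$. In this way $\check C(S_N)$ gives $\cL\otimes_RR_N$.

\begin{prop}\label{prop:cech}
The natural maps $\check C(S_N)\to\check C(A)\leftarrow A$ are quasi-isomorphisms of level-graded dg algebras.
\end{prop}

\begin{proof}
By Proposition \ref{prop:contraction}, the inclusion $S_N\to A$ is a quasi-isomorphism in positive levels. Each element of the cohomology of its cone is therefore killed by a power of $\vartheta_I$. So the inclusion becomes a quasi-isomorphism after inverting $\vartheta_I$, which proves the claim for the first map.

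For the second map, it suffices to show that the $\vartheta_v$ generate the unit ideal in the ring of $0$-forms in $A$. Let $W_v$ be the open star of $v$ in $\cP$. On each chamber meeting $W_v$, the function $\vartheta_v$ is $z^v$ plus a nilpotent, so it is invertible. Its inverse is compatible along each wall $\fp$ meeting $W_v$. Indeed, if $\fp$ is a slab or a boundary wall, then $v\in\Lambda_\fp$ and $z^v$ is a unit in the ring of compatible elements. For any other wall, this ring is the graph of a ring isomorphism. Now choose a PL partition of unity $\chi_v$ subordinate to the cover $\{W_v\}$. Then $\chi_v\vartheta_v^{-1}\in A_{-1}$ and $\sum_v(\chi_v\vartheta_v^{-1})\vartheta_v=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:intro} by summing over trees}

We write compositions from left to right, and use the $A_\infty$ relations
\[
\sum_{0\le i<j\le k}(-1)^{|p_1|+\dots+|p_i|-i}\,\mu\big(p_1,\dots,p_i,\mu(p_{i+1},\dots,p_j),p_{j+1},\dots,p_k\big)=0 .
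\]
A dg category satisfies them with $\mu_1=\dd$ and $\mu_2(\alpha,\beta)=\alpha\star\beta:=(-1)^{|\alpha|}\alpha\beta$.

Fix $N$, and choose a contraction as in Proposition \ref{prop:contraction} for each complex $\Hom(i,j)=A_{j-i}$. For negative levels this means choosing $\lambda_{ij}$ and delta-forms $\delta_{ij,q}$. Define
\begin{equation}\label{eq:transfer}
f_1:=\iota,\qquad f_k:=-K\sum_{i=1}^{k-1}f_i\star f_{k-i},\qquad \mu^{\lambda,\delta}_k:=\pi\sum_{i=1}^{k-1}f_i\star f_{k-i}\qquad(k\ge2).
\end{equation}
By the homotopy transfer theorem \cite{KS,Ma}, the $\mu^{\lambda,\delta}_k$ define a minimal $A_\infty$ category $\cT^{\lambda,\delta}$ with morphism modules $V_{j-i}$, and the $f_k$ define a quasi-isomorphism from it to the dg category given by $A$. This holds over any commutative ring, and requires no side conditions on $K$.

We regard $\delta_{ij,q}$ as a density in the parameter $a_{ij,q}$, and write $\delta(a)$ for the product of these densities over the finitely many relevant parameters. Let $n^0_\Gamma(\lambda,a)$ be the iterated limit of $n_\Gamma(\lambda,a,b)$ in the coordinates of $b$.

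\begin{lemma}\label{lem:average}
Let $\ell_0,\dots,\ell_k$ be pairwise distinct, and let $|p_0|=\sum_{i\ge1}|p_i|+2-k$. The coefficient of $p_0$ in $\mu^{\lambda,\delta}_k(p_1,\dots,p_k)$ is
\[
\sum_\Gamma\epsilon(\Gamma)\,c(\Gamma)\int n^0_\Gamma(\lambda,a)\,\delta(a).
\]
\end{lemma}

\begin{proof}
Expand \eqref{eq:transfer} as a sum over ribbon trees, and fix one tree. Let $\alpha_e$ be the form obtained at the end of an incoming or internal edge $e$. We claim that, at almost every $x\in B$,
\begin{equation}\label{eq:branch}
\alpha_e=\sum_{\Gamma'}\epsilon(\Gamma')\,c(\Gamma')\Big(\int_{\mathrm{fiber}}\ev^*\delta\Big)z^{m_{\Gamma'}}.
\end{equation}
Here $\Gamma'$ runs over the types of the branch ending with $e$, and $m_{\Gamma'}$ is the final exponent. The fiber consists of the branches which end at $x$, and is oriented by its $D_e$ coordinates. The form $\delta$ is the ordered wedge product of the delta-forms at the targets, and $\epsilon(\Gamma')$ is the part of \eqref{eq:sign} which belongs to the branch. In particular, $\alpha_e$ has degree $g_e$.

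For an incoming edge, \eqref{eq:branch} is the definition of $\vartheta_p$ or of $\delta_qz^{d_eq}$. At a vertex, the exponents add and the fibers multiply. The product $\star$ contributes the sign $(-1)^{g_{e_1}}$, and merging the two fiber integrals contributes $(-1)^{g_{e_1}D_{e_2}}$. This is the vertex factor in \eqref{eq:sign}.

Along an internal edge we apply $-K$. By \eqref{eq:Phi}, the term $H_\infty$ or $H_T$ appends a broken path with its weight, and adds the coordinate $T_e$. In the negative case, the range of $T_e$ corresponds to ratios greater than $\lambda_e$. The term $-z^{d_eq}\kappa_qr_q$ appends a path of ratio $\lambda_e$, and then applies $-\kappa_q$. For $q\in\partial B$, this is integration over the coordinate $y_1$ of the tail.

For $q\notin\partial B$, we use the identity
\[
\int_{-\infty}^{x_j}\Big(\eta-\delta_j\int_\RR\eta\Big)=\Big(\iint_{y_j<x_j<a_j}-\iint_{a_j<x_j<y_j}\Big)\,\delta_j(a_j)\,\eta(y_j)\,\dd a_j\,\dd y_j .
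\]
Let $Z_{j,\varsigma}$ be the space of tails \eqref{eq:tail} which end at $x$ and have $\sgn(a_j-y_j)=\varsigma$, with coordinates $(a_j,\dots,a_n,y_1,\dots,y_j)$. Then
\begin{equation}\label{eq:tailintegral}
k_je_{j-1}\cdots e_1\,\omega=(-1)^{n(j-1)}\sum_{\varsigma=\pm1}\varsigma\int_{Z_{j,\varsigma}}a^*\delta_q\wedge y^*\omega .
\end{equation}
Indeed, both sides only see the terms of $\omega$ which are divisible by $\dd y_1\cdots\dd y_j$. On the left, $\iota_j$ contributes the sign $(-1)^{j-1}$. On the right, moving the $n+1$ fiber differentials past $\dd x_1\cdots\dd x_{j-1}$ contributes $(-1)^{(n+1)(j-1)}$. In our situation $\omega$ has degree $g_e+1$. So moving $a^*\delta_q$ to the right, and including the minus sign of $-\kappa_q$, gives the tail factor in \eqref{eq:sign}.

In each step, the map to the initial point of the edge is piecewise a submersion, so null sets can be ignored. The integrands and their domains are bounded, once $T_e$ is replaced by $1/T_e$ near infinity. So Fubini's theorem applies, and \eqref{eq:branch} follows by induction.

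If the outgoing edge is negative, then $\pi$ appends a path of ratio $\lambda_e$ and integrates over its end in $U_{p_0}$. The desired coefficient is therefore
\[
\sum_\Gamma\epsilon(\Gamma)c(\Gamma)\int_{\fM_\Gamma}\ev^*\delta=\sum_\Gamma\epsilon(\Gamma)c(\Gamma)\int n_\Gamma(\lambda,a,b)\,\delta(a),
\]
by the change of variables formula; here $n_\Gamma$ does not depend on $b$. We have used that different edges have different labels, so that their targets are independent parameters.

If the outgoing edge is positive, the same expression gives, for almost every $b\in U_{p_0}$, the value at $b$ of the coefficient of $z^{d_ep_0}$ in $\sum_i f_i\star f_{k-i}$. This coefficient is a continuous function, and $\pi$ evaluates it at $p_0$. Taking the iterated limit in $b$, with dominated convergence, proves the lemma.
\end{proof}

\begin{lemma}\label{lem:finite}
Given $N$ and finitely many sequences of pairwise distinct integers, one can choose $\lambda$ and $\delta$ so that the products of $\cT^{\lambda,\delta}$ on these sequences are given by the counts of Definition \ref{def:count} modulo $\fm^N$.
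\end{lemma}

\begin{proof}
Only finitely many types $\Gamma$ and finitely many parameters are involved. Apply \eqref{eq:box} to the vector of all the functions $n^0_\Gamma$. We obtain a box of parameters $(\lambda,a)$, as close to $0$ as we wish, on which $n^0_\Gamma=\Lim n_\Gamma$ for every $\Gamma$. Choose the $\lambda_{ij}$ in the corresponding intervals of this box, and choose each factor of each $\delta_{ij,q}$ with support in the corresponding interval. The integrals in Lemma \ref{lem:average} are then equal to $\Lim n_\Gamma$.
\end{proof}

The choices in Lemma \ref{lem:finite} depend on $N$ and on the sequences, and the walls may become dense as $N$ grows. We remove this dependence by comparing all the categories $\cT^{\lambda,\delta}$ with a single minimal model.

\begin{lemma}\label{lem:model}
There are a minimal $A_\infty$ category $\cM$ over $R$, with the morphism modules listed in Theorem \ref{thm:intro}, and a quasi-isomorphism $\cM\to\cL$ which sends each $p$ of positive level to $\vartheta_p$. For all $N$, $\lambda$ and $\delta$, there is an $A_\infty$ isomorphism $\cM\otimes_RR_N\to\cT^{\lambda,\delta}$ whose linear term is the identity.
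\end{lemma}

\begin{proof}
The \v Cech complex of $\cO(d)$ is a bounded complex of flat $R$-modules with finitely generated cohomology. It is therefore quasi-isomorphic, compatibly with base change, to a bounded complex $G$ of finite free modules whose differential vanishes modulo $\fm$. By Propositions \ref{prop:contraction} and \ref{prop:cech}, the cohomology of $G\otimes R_N$ is free, of a rank which does not depend on $N$. For $N=1$ this is the rank of $G$. Comparing lengths shows that the differential vanishes modulo $\fm^N$ for every $N$, so it is zero. Hence $H^*(\cX,\cO(d))$ is free and commutes with base change, and it is the inverse limit of the modules $V_d$.

We now use Kadeishvili's theorem \cite{Ka}, in the following form over a commutative ring (see \cite{Pe}; the proof is the same with several objects). A dg category with free cohomology modules has a minimal model. Any two minimal models are related by an $A_\infty$ isomorphism whose linear term is the induced identification of cohomology.

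The first assertion gives $\cM$. By Proposition \ref{prop:cech}, both $\cM\otimes R_N$ and $\cT^{\lambda,\delta}$ are minimal models of the dg category given by $\check C(A)$, with the same identification of cohomology. The second assertion gives the isomorphism.
\end{proof}

\begin{theorem}\label{thm:main}
For every perturbation datum, there is a minimal $A_\infty$ category $\cT$ over $R$ whose products on pairwise distinct objects are given by the counts of Definition \ref{def:count}, together with an $A_\infty$ isomorphism $\cM\to\cT$ whose linear term is the identity. In particular, $\cT$ has the properties stated in Theorem \ref{thm:intro}.
\end{theorem}

\begin{proof}
Let $\varphi_1=\mathrm{Id}$, and let $\varphi_k$, $k\ge2$, be any $R$-multilinear maps of degree $1-k$ on composable morphisms of $\cM$. There is a unique minimal $A_\infty$ category $\varphi_*\cM$ for which $\varphi:\cM\to\varphi_*\cM$ is an $A_\infty$ isomorphism \cite[Section (1c)]{Se}. Each structure constant of $\varphi_*\cM$ is a polynomial over $R$ in finitely many matrix entries of $\varphi$.

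Choose a filtered $\CC$-linear isomorphism $R\cong\prod_r\fm^r/\fm^{r+1}$. Then $\varphi$ is described by countably many complex unknowns $t_1,t_2,\dots$. The requirement that the products of $\varphi_*\cM$ on pairwise distinct objects be the tropical counts becomes a system of equations in $\CC[t_1,t_2,\dots]$.

Any finite subsystem involves finitely many sequences of objects, and only involves their products modulo some $\fm^N$. By Lemmas \ref{lem:finite} and \ref{lem:model}, it has a solution. So the equations generate a proper ideal, which lies in a maximal ideal. The residue field has countable dimension over $\CC$. It must equal $\CC$, since a transcendental element $s$ would give uncountably many independent elements $(s-c)^{-1}$, $c\in\CC$. Thus the whole system has a complex solution $\varphi$, and we take $\cT:=\varphi_*\cM$.
\end{proof}

\begin{example}
We compute a higher product modulo $\fm$. Let $q,p_1,\dots,p_{n+1}$ be interior points of one maximal cell $\sigma$, of levels $-d_0,d_1,\dots,d_{n+1}$, where all $d_i>0$ and no sum $d_1+\dots+d_j$ equals $d_0$. Suppose that the $p_j$ are affinely independent, and that
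\[
d_0q=\sum_{j=1}^{n+1}c_jd_jp_j
\]
with distinct numbers $c_j\in(0,1)$. A tree with a vertex whose two branches contain only positive inputs has an edge with $g_e<0$, and does not contribute. So only the comb contributes to $\mu_{n+2}(q,p_1,\dots,p_{n+1})$. Its edges are straight and lie over $\sigma$, and the edge leaving its $j$-th vertex has exponent
\[
m_j=-d_0q+d_1p_1+\dots+d_jp_j .
\]
These vectors are linearly independent because $c_1\ne1$, which excludes tails for small parameters. A tree exists precisely when $q=\sum_{j=1}^{n+1} T_jm_j$ with all $T_j>0$. It is then nondegenerate, and lies in the simplex spanned by the $p_j$. Solving gives
\[
T_j=\frac{c_j-c_{j+1}}{d_0(1-c_1)},\qquad c_{n+2}:=0 .
\]
Hence, with $p_0:=[m_{n+1}]$, we have modulo $\fm$
\[
\mu_{n+2}(q,p_1,\dots,p_{n+1})\equiv
\begin{cases}
\pm p_0&\text{if }c_1>c_2>\dots>c_{n+1},\\
0&\text{otherwise.}
\end{cases}
\]
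The terms of higher order come from the wall functions met by the edges, and are given by Definition \ref{def:count}.
\end{example}

\end{document}
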